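\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Nb}{\mathbf{N}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Volume growth and the topological Bernstein problem]{Volume growth, one end and the topological Bernstein problem in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
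We construct complete, properly embedded, non-flat minimal hypersurfaces of $\R^4$ which are diffeomorphic to $\R^3$ and have Euclidean volume growth, with density $3$ at infinity. Thus, in the Bernstein-type theorems for minimal submanifolds with one end, the decay of the curvature cannot be replaced by finite volume growth, even if the submanifold is embedded and contractible. The examples come from the union of a catenoid and a hyperplane through its axis: the cylinder along which they cross is replaced by the product of Scherk's surface with a line, wound in a spiral.
\end{abstract}
\maketitle

\section{Introduction}\label{Intr}

It is an old problem to decide how far a complete minimal submanifold is determined by its behaviour at infinity. If $P^m$ is minimal and properly immersed in a Euclidean space, and $D_r$ is its extrinsic ball of radius $r$, the volume growth
$$\Theta(P)=\lim_{r\to\infty}\frac{\Vol(D_r)}{\omega_m r^m}\in[1,\infty]$$
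exists, and it equals $1$ only for planes. Let $\mathcal E(P)$ be the number of ends and $B^P$ the second fundamental form. For $m>2$, Anderson \cite{An} proved that finite total curvature implies
\begin{equation}\label{ends}
\Theta(P)\le \mathcal E(P),
\end{equation}
so that $P$ is flat if it has one end. Kasue and Sugahara \cite{KS} obtained gap theorems of the same kind from a pointwise decay of the curvature. Gimeno and Palmer \cite{GP} proved \eqref{ends} when $r\Vert B^P\Vert\to0$, and extended it to radially symmetric ambient spaces.

The curvature hypotheses in these results force finite topology and finite volume growth, and one would like to know whether topology and volume growth alone account for the rigidity. The products with a line of Enneper's surface, the catenoid and the helicoid all have one end. But the first is not embedded, the second is not contractible, and the third has $\Theta=\infty$. This leaves two issues.
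\begin{enumerate}
\item Is a properly embedded, contractible minimal hypersurface of $\R^4$ with $\Theta<\infty$ a hyperplane?
\item If not, are there at least only finitely many such hypersurfaces, up to similarity, with a given bound on $\Theta$?
\end{enumerate}
We call the first one the \emph{topological Bernstein problem}; as far as we recall, the question goes back to Colding and Minicozzi.

There is good evidence for a positive answer. The analogous statement in $\R^3$ is true, for instance by \cite{MR}. In $\R^4$ it is true if a tangent cone at infinity has a smooth link of multiplicity one: by \cite{Si} the link is then a sphere, and by \cite{Al} it is an equator. Recently Aryan and McWeeney \cite{AM}, using the volume estimates of Colding and Minicozzi \cite{CM}, proved it for hypersurfaces in a slab, and for hypersurfaces of bounded curvature in a half-space. We show that the answer to both questions is nevertheless negative.

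\begin{theorem}\label{main}
Let $\Kc\subset\R^4$ be the three-dimensional catenoid and let $\Pi$ be a hyperplane containing its axis. For every sufficiently small $\tau>0$ there is a smooth, complete, properly embedded minimal hypersurface $P_\tau\subset\R^4$ such that:
\begin{enumerate}
\item $P_\tau$ is diffeomorphic to $\R^3$.
\item $\Theta(P_\tau)=3$. In particular $P_\tau$ is not flat.
\item $C^{-1}r^{1/2}\le\tau\sup_{D_r}\Vert B^{P_\tau}\Vert\le Cr^{1/2}$ for $r\ge2$, with $C$ independent of $\tau$.
\item As $\tau\to0$, $P_\tau$ converges to $\Kc\cup\Pi$, smoothly away from $\Kc\cap\Pi$.
\end{enumerate}
\end{theorem}

The geometric idea is simple. The intersection $\Kc\cap\Pi$ is a cylinder, and it cuts $\Kc\cup\Pi$ into three copies of $\R\times(\text{disc})$ and one of $\R\times(\text{half-cylinder})$. We remove the crossing by inserting the product of Scherk's singly periodic surface with a line. The lines are almost the parallels of the cylinder, but they advance by exactly one period at each turn. One period of Scherk's surface is a sphere with four holes. Three holes are closed by the discs, so the result is $\R\times\R^2$.

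Desingularization of minimal surfaces by Scherk's surface is due to Traizet \cite{Tr} and Kapouleas \cite{Ka}. Periodic analogues of Scherk's surface in higher dimensions were found by Pacard \cite{Pa} and by Choe and Hoppe \cite{CH}. Our main difficulty is that Scherk's surface is unstable, so its product with a line carries a continuum of bounded Jacobi fields. In compact problems such resonances are avoided by excluding values of a parameter, as in \cite{MMP}. Here they are present for every $\tau$, and we let the corresponding waves escape to infinity. Long waves are governed by a hyperbolic equation for the phase of the spiral, in the spirit of Whitham's modulation theory \cite{Wh}. Short waves are converted into long ones by a positive commutator estimate of Mourre type \cite{Mou}. Linearizing at a smoothed approximation, an idea from the Nash--Moser method \cite{Mos}, makes up for the loss of derivatives.

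\subsection{Outline}
Section \ref{Prelim} describes the building blocks, the approximate solutions and their equations. Section \ref{Main} states two linear theorems and the existence theorem, and Section \ref{Cor} lists some consequences. The three theorems are proved in Sections \ref{Long}, \ref{Short} and \ref{Fix}. Theorem \ref{main} and the corollaries are proved in Section \ref{End}.

\section{Preliminaries}\label{Prelim}

Constants never depend on $\tau$. We fix a smooth cutoff $\vartheta$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\subsection{The catenoid and the hyperplane}
Let $X_1,\dots,X_4$ be the coordinates of $\R^4$. Put $\rho(t)=(\cosh 2t)^{1/2}$ and
$$\Kc=\Big\{\Big(\rho(t)\,o,\int_0^t\rho^{-1}\Big):\ t\in\R,\ o\in S^2\Big\},\qquad \Pi=\{X_3=0\}.$$
The ends of $\Kc$ are asymptotic to two hyperplanes $X_4=\pm h_0$. The cylinder $Z=\Kc\cap\Pi$ has coordinates $x=(t,\theta)$ and metric $\rho^2(dt^2+d\theta^2)$. It bounds four \emph{wings}: the halves $W_1=\Kc\cap\{X_3\ge0\}$ and $W_2=\Kc\cap\{X_3\le0\}$, and the two parts $W_3$, $W_4$ of $\Pi$, where $W_4$ contains the axis.

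Let $y_1=X_3$. Let $y_2$ be the signed distance to $Z$ of the projection on $\Pi$, positive in $W_3$. For $|y_2|<c$ the Euclidean metric is
$$dy_1^2+dy_2^2+\rho^2\big((1-k_1y_2)^2dt^2+(1-k_2y_2)^2d\theta^2\big),\qquad k_j=O(\rho^{-3}),$$
and $\Kc=\{y_2=g(x,y_1)\}$, with $g=O(y_1^2\rho^{-3})$ even in $y_1$. Graphs over $\Pi$ are taken along $\partial_{y_1}$. Graphs over $\Kc$ are taken along a unit transversal field, smooth at the scale $\rho$, which has the symmetries of $\Kc\cup\Pi$ and equals $\partial_{y_2}$ for $|y_1|<c\rho$. We write $H_i(v_i)$ for the mean curvature of the graph of $v_i$ over $W_i$, and $J_i$ for its linearization at $0$. The jumps of $v=(v_1,\dots,v_4)$ along $Z$ are
$$[v]=(v_2-v_1,\ v_4-v_3),\qquad [\partial_\perp v]=\big(\partial_{y_1}(v_2-v_1),\ \partial_{y_2}(v_4-v_3)\big).$$

A \emph{shell} is a set $A=\{2^{j-1}<1+|X|<2^{j+2}\}$, $j\ge0$. In estimates, functions of $\rho$ are regarded as functions of the shell, through $\rho\simeq2^j$. On $Z$, $\Kc$ and $\Pi$, derivatives $\partial$ and norms refer to the metric divided by $\rho^2$. In this metric $W_1$, $W_2$ and $W_4$ are uniformly regular, but $W_3$ is a thin slab. For this reason \emph{functions with index $3$ are defined and measured on all of $\Pi$}, although equations for them are required only on $W_3$.

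Let $\Gamma$ be the group generated by
$$X\mapsto(-X_1,-X_2,-X_3,X_4)\quad\text{and}\quad X\mapsto(X_1,-X_2,X_3,-X_4).$$
A displacement or a mean curvature is $\Gamma$-invariant when the corresponding vector field is.

\begin{proposition}\label{wings}
Let $0<\mu<1$. For $\Gamma$-invariant data, the problem $J_iv_i=F_i$, $[v]=f$, $[\partial_\perp v]=f'$ has a linear solution operator such that, for all $j\ge1$,
$$\Vert v\Vert_{H^{j+3/2}(A)}\le C_j\Big(\max_{A'\cap A\neq\emptyset}M_j(A')+\rho^{-\mu}\sup_{A'}\rho^{\mu}M_1(A')\Big),$$
where $M_j=\Vert\rho^2F\Vert_{H^{j-1/2}}+\Vert f\Vert_{H^{j+1}}+\Vert\rho f'\Vert_{H^j}$.
\end{proposition}

\begin{proof}
The problems on $\Kc$ and on $\Pi$ are independent. After subtracting a function with the given jumps, we must invert the Jacobi operator on functions of size $\rho^{-\mu}$. On a three-dimensional asymptotically flat manifold this is a Fredholm problem of index zero \cite{Ba}, and on $\Pi$ it has no kernel.

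On $\Kc$ we separate variables. The Jacobi fields of degree $0$ come from the vertical translation and the dilation. Their limits at the two ends are proportional to $(1,-1)$ and $(h_0,h_0)$, so no combination decays. Degree $1$ is excluded by $\Gamma$. Higher degrees are excluded by comparison with the positive solution $\rho^{-2}$ of degree $1$.

The higher estimates are the local ones for a transmission problem. On $\Pi$ we must check that the thinness of $W_3$ does no harm. Solving first on all of $\Pi$, we may assume $F_3=0$. Split the remaining data into parts supported in $\{X_4>-h_0/2\}$ and in $\{X_4<h_0/2\}$. The solution for the first part is harmonic on $W_3\cup\{X_4<-2h_0/3\}$, which is a uniformly Lipschitz domain, and it sees a single interface. So its estimates are uniform, and Stein's extension from that domain defines $v_3$ on $\Pi$. The second part is treated in the same way.
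\end{proof}

\subsection{Scherk's surface}
Let
$$\Sigma=\{Q=(q_1,q_2,\phi)\in\R^2\times\R/2\pi\Z:\ \sinh q_1\sinh q_2=\cos\phi\}$$
and $|q|=\max|q_j|$. This minimal surface has unit normal
$$\nu=\Big(\tanh q_2,\ \tanh q_1,\ \frac{\sin\phi}{\cosh q_1\cosh q_2}\Big),$$
which maps it conformally onto $S^2$ minus four points. We number the ends $q_1\to+\infty$, $q_1\to-\infty$, $q_2\to+\infty$, $q_2\to-\infty$ from $1$ to $4$. As in \cite{MoR}, the Gauss map turns the Jacobi operator $J=\Delta+\Vert B^\Sigma\Vert^2$ into a multiple of $\Delta_{S^2}+2$. It turns the form $\mathcal Q(u)=\int|\nabla u|^2-\Vert B^\Sigma\Vert^2|u|^2$ into $\int_{S^2}|\nabla u|^2-2|u|^2$.

The surface is invariant under the two mirrors $q\mapsto\pm(q_2,q_1)$, under $\phi\mapsto-\phi$, and under the glide
$$\gamma(q_1,q_2,\phi)=(-q_1,q_2,\phi+\pi).$$
We call a function \emph{symmetric} if, like $\nu_3$, it is even under the two mirrors and odd under $\gamma$.

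Let $\chi_i$ be a cutoff depending on $|q|$, supported in the part $|q|\ge3$ of the $i$-th end and equal to $1$ far out, with $\chi_2=\chi_1\circ\gamma$. Put
$$\varsigma=\big(\tfrac12(\chi_2-\chi_1)\nu_2,\ \chi_4\nu_1\big),\qquad e_l=\Vert B^\Sigma\Vert^2\nu_l\quad(0\le l\le3,\ \nu_0=1).$$
For $0<\beta<1$, let $\mathbb F_\beta$ and $\mathbb U_\beta$ be the spaces of functions orthogonal to $\nu_3$ whose derivatives of order at most $10$, respectively $12$, lie in $e^{-\beta|q|}L^2(\Sigma)$. We omit $\beta$ when it is $1/2$.

\begin{proposition}\label{cell}
The map $(U,b)\mapsto J(U+b\cdot\varsigma)$ is an isomorphism from $\mathbb U_\beta\times\R^2$ onto $\{F\in\mathbb F_\beta:\int F\nu_1=\int F\nu_2=0\}$. Moreover $J$ is an isomorphism between the symmetric parts of $\mathbb U_\beta$ and $\mathbb F_\beta$. Finally, for compactly supported $u$,
\begin{equation}\label{coer}
\mathcal Q(u)\ge\frac23\int|\nabla u|^2-C\sum_{l=0}^3\Big|\int ue_l\Big|^2 .
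\end{equation}
\end{proposition}

\begin{proof}
On $S^2$ the equation $Ju=F$ has a right-hand side in $L^p$ for some $p>1$. So it has a continuous solution exactly when $F$ is orthogonal to $\nu_1,\nu_2,\nu_3$, and the solution is unique modulo these functions. On each cylindrical end it tends to a constant at the rate $e^{-\beta|q|}$. A unique choice of the free constants puts it in the form $U+b\cdot\varsigma$. A symmetric $F$ is orthogonal to $\nu_1$ and $\nu_2$, and the four limits of a symmetric solution vanish. Inequality \eqref{coer} holds because the eigenvalues of $S^2$ are $0,2,6,\dots$
\end{proof}

We also need the spectrum of $\Lc(\xi)=-e^{-i\xi\phi}Je^{i\xi\phi}$ for $\xi\in\R$.

\begin{proposition}\label{band}
On $\gamma$-invariant functions, $\Lc(\xi)$ has an eigenvalue $\lambda(\xi)$, and an orthogonal projection $E(\xi)$ onto a corresponding eigenfunction, both analytic in $\xi$, such that:
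\begin{enumerate}
\item $\Lc(\xi)\ge c\dist(\xi,\Z)^2$ on the kernel of $E(\xi)$.
\item $\lambda$ is even and $2$-periodic, and for $|\xi|\le1$
$$c(1-|\xi|)^2\le-\lambda(\xi)\le C(1-|\xi|)^2,\qquad \xi\lambda'(\xi)\ge c\,\xi^2(1-|\xi|).$$
\end{enumerate}
\end{proposition}

\begin{proof}
We study $\mathcal Q$ on functions on the periodic surface in $\R^3$ which satisfy $u\circ\gamma=e^{i\pi\xi}u$. The functions even under both mirrors form an invariant subspace.

A function in the orthogonal complement is a sum of functions which are odd under a mirror and are multiplied by $e^{2\pi i\xi}$ over a period. On one side of that mirror, one of the Jacobi fields $f=\nu_1\pm\nu_2$ is positive, so $\mathcal Q(u)=\int f^2|\nabla(u/f)|^2$. On the circles of the ends this controls $\dist(\xi,\Z)^2|u|^2$. The compact part is then controlled by $\mathcal Q(|u|)\le\mathcal Q(u)$ and the Dirichlet spectral gap of the hemisphere. This gives (1) on the complement.

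An even function is determined by its restriction to $\Sigma'=\{q_1\ge|q_2|,\ 0\le\phi\le\pi\}$. The Gauss image of $\Sigma'$ is an octant, whose Neumann eigenvalues are $0,6,\dots$ Hence, on a subspace of codimension one,
$$\mathcal Q(u)\ge\tfrac23\int|\nabla u|^2\ge c\dist(\xi,2\Z)^2\int|u|^2 .$$
Let $\lambda(\xi)$ be the bottom of the even spectrum. The Jacobi field $\nu_3$ vanishes on $\phi=0$ and $\phi=\pi$, with negative outer derivative. Adding to it a small multiple of a bump at these two edges gives $\lambda(\xi)\le-c|1+e^{i\pi\xi}|^2$. So $\lambda$ is simple and isolated in the even spectrum, hence analytic, and (1) follows. Also $\lambda(1)=0$, with eigenfunction $\nu_3$. As $\lambda$ is even about $1$, we get the two-sided bound and $\lambda''(1)<0$.

Now let $0<\xi<1$. Split $u$ into its even and odd parts under the involution $(q_1,-q_2,\pi-\phi)$ of $\Sigma'$, and write them as $\cos(\pi\xi/2)u_1$ and $-i\sin(\pi\xi/2)u_2$. On the half $\phi\le\pi/2$ the boundary conditions become $u_1=u_2$ at $\phi=0$ and $u_2=0$ at $\phi=\pi/2$. They do not depend on $\xi$. With $r=\sin^2(\pi\xi/2)$,
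$$\lambda=\min\frac{(1-r)\mathcal Q(u_1)+r\mathcal Q(u_2)}{(1-r)\Vert u_1\Vert^2+r\Vert u_2\Vert^2}.$$
At the normalized minimizer, $d\lambda/dr=(\mathcal Q(u_2)-\lambda\Vert u_2\Vert^2)/(1-r)$. Here $u_2\ne0$, since otherwise $u$ would vanish at $\phi=0,\pi$, and the positivity of $\nu_3$ would give $\lambda\ge0$. The odd extension of $u_2$ has mean zero on the octant, so $\mathcal Q(u_2)>0$. Therefore $\lambda'>0$ on $(0,1)$.

Finally, let $u_0>0$ be the ground state at $\xi=0$ and let $u$ be the normalized one at $\xi$. As in \cite{KiS}, $\lambda(\xi)-\lambda(0)=\int u_0^2|\nabla(u/u_0)|^2$. Restricting the integral to a compact piece of the end shows that it is at least $c\xi^2$ for small $\xi$. So $\lambda''(0)>0$, and (2) follows.
\end{proof}

\subsection{Spiral hypersurfaces}
For small $\tau>0$ put
$$\ell=\tau\rho^{-1/2},\quad \e=\frac\ell\rho,\quad \zeta=\int_0^t\frac{dt}{\e},\quad \varpi=\rho^{-3/8},\quad R=(\log\e)^2,\quad \D=\e\partial .$$
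The length $\ell$ will be the size of Scherk's surface. Note that $\varpi=(\e/\tau)^{1/4}$, and that $e^{-cR}$ is smaller than every power of $\e$.

Our unknown is $w=(\psi,U,v)$, where $\psi:Z\to\R$, $U:Z\to\mathbb U$, and $v$ consists of four functions on the wings. On each shell we measure it by
$$|w|_m=\e\Vert\psi\Vert_{C^m}+\e^{-1}\Vert U\Vert_{C^m}+\ell^{-1}\Vert v\Vert_{C^m}+(\e\ell)^{-1}\Vert[v]\Vert_{C^m},$$
where $C^m$ stands for $W^{m,\infty}$. A component multiplied by its weight in this formula is called \emph{normalized}. The phase, the wave vector and the centre of $w$ are
$$\Phi=\zeta+\theta+\psi\in\R/2\pi\Z,\qquad p=\D\Phi,\qquad a=\big(v_3,\tfrac12(v_1+v_2)\big)\big|_Z .$$
We always assume that $|w|_{15}\le C$ and that $p$ is close to $p_0=(1,0)$.

Fix a field $\mathbf n$ along $\Sigma$ with the symmetries of $\nu$ and with $\mathbf n\cdot\nu=1$. For $|q|\ge2$ we take it orthogonal to the asymptotic plane of the end. Given $(x,Q)\in Z\times\Sigma$ with $|q|\le\e^{-1/4}$, write $Q+U\mathbf n=(\tilde q,\tilde\phi)$. On the ends, multiply the small coordinate of $\tilde q$ by $\vartheta(|q|/2R)$. Put $\hat y=a+\ell\tilde q/|p|$, and
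\begin{align*}
y_1&=\hat y_1+\sum_{i=3,4}\chi_i\,\big(v_i(x,\hat y_2)-a_1\big),\\
y_2&=\hat y_2+\sum_{i=1,2}\chi_i\,\big((g+v_i)(x,\hat y_1)-a_2\big).
\end{align*}
We require that $v_i$ be evaluated only in $W_i$; this is arranged in Subsection \ref{base}. Let $X_w(x,Q)\in\R^4$ be the point with coordinates $(x,y)$.

\begin{definition}
The \emph{leaves} are the level sets in $Z\times\Sigma$ of $\mathsf c=\tilde\phi-\Phi\in\R/2\pi\Z$. The hypersurface $P_w$ is the image under $X_w$ of the leaf $\mathsf c=0$, continued by the four graphs of $v$, with which it agrees for $|q|\ge4R$.
\end{definition}

For fixed $x$ the map $Q\mapsto(y,\tilde\phi)$ is an embedding, so $P_w$ is properly embedded. Near $Z$ and at the scale $\ell$, each leaf is close to the product of Scherk's surface with a line.

The generators of $\Gamma$ act on $Z\times\Sigma$ by $(t,\theta+\pi,\gamma Q)$ and $(-x,q,-\phi)$. Unless we say otherwise, all objects are $\Gamma$-invariant. For $\psi$ this means that it is $\pi$-periodic in $\theta$ and odd in $x$.

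\subsection{The equations}
We treat all the leaves at once. Their unit normal $\Nb$, oriented like $\nu$, and their mean curvature $H=\dv\Nb$ are then functions of $(x,Q)$ which vary slowly with $x$. Define $\Omega$ and the current $\mathcal J$ by
$$X_w^*(d\Vol_{\R^4})=\rho^2\ell^2\,\Omega\,dt\,d\theta\,dA_\Sigma,\qquad \mathcal J=\int_\Sigma\rho\,\big(dt(\Nb),d\theta(\Nb)\big)\,\Omega .$$
Note that $\Omega=0$ for $|q|\ge4R$. The form $\det(\Nb,dX_w,dX_w,dX_w)$ has exterior derivative $H\,X_w^*(d\Vol)$. Integrating over $\Sigma$, and using that $\rho\ell^2$ is constant, we obtain the conservation law
\begin{equation}\label{cons}
\int_\Sigma\ell H\,\Omega=\e\dv\mathcal J,
\end{equation}
where $\dv$ is the flat divergence in $(t,\theta)$. This is the reason for our choice of $\ell$.

Write $\vartheta_R=\vartheta(|q|/R)$ and $e_*=e_3/\int e_3\nu_3$, and put
$$\mathcal I=\vartheta_R\,\ell\Big(H-\sum_i\chi_iH_i(v_i)\Big)-(1-\vartheta_R)JU,$$
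where $H_i$ is evaluated at the same point as $v_i$. Our operator is $\G=(\G_0,\dots,\G_5)$, with
$$\G_0=\mathcal I-e_*\int_\Sigma\mathcal I\nu_3,\qquad \G_i=H_i(v_i)\quad(1\le i\le4),\qquad \G_5=\dv\mathcal J .$$
It takes values among the \emph{sources} $F=(F_0,\dots,F_5)$, with $F_0:Z\to\mathbb F$, which we measure by
$$|F|_m=\e^{-1}\Vert F_0\Vert_{C^m}+\rho^2\ell^{-1}\sum_{i=1}^4\Vert F_i\Vert_{C^m}+\Vert F_5\Vert_{C^m}.$$
The component $F_5$ has the symmetries of $\psi$. A source defines the function
$$\langle F\rangle_w=\ell^{-1}\vartheta_R\,\big(F_0+f(x)e_*\big)+\sum_{i=1}^4\chi_iF_i,$$
where $f$ is determined by $\int_\Sigma\ell\langle F\rangle_w\Omega=\e F_5$. We restrict it to $P_w$, where it continues as $F_i$ on the wings. By \eqref{cons},
\begin{equation}\label{Hw}
H=\langle\G(w)\rangle_w+O(\e^\infty)\quad\text{in } C^1(P_w).
\end{equation}

After a dilation by $1/\ell$, the quantities $\ell H$, $\Omega$ and $\rho\,dx(\Nb)$ are smooth functions of $Q$, of $p$, and of the following \emph{small quantities}:
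\begin{enumerate}
\item[(a)] $\D^jp$ and $\D^j\log\rho$, for $j=1,2$;
\item[(b)] the derivatives of $U$ of order at most $2$ with respect to $\D$ and $\nabla^\Sigma$;
\item[(c)] $\ell k_j$, $y_2k_j$ and $y_2\D k_j$;
\item[(d)] the Euclidean gradients of $a$, $g$, $v_i$, and $\ell$ times their Euclidean Hessians;
\item[(e)] on the support of $d\chi_i$, the offset $(g+v_i-a_2)/\ell$ or $(v_i-a_1)/\ell$.
\end{enumerate}
Each of them is $O(\e(1+|q|))$; for (e) we use the bound on $[v]$. When all of them vanish and the cutoffs in $R$ are ignored, the leaves are exactly the product of a line with Scherk's surface scaled by $\ell/|p|$. Then
\begin{equation}\label{flat}
\mathcal I=0,\qquad \Omega=\nu_3|p|^{-2},\qquad \mathcal J=c_0\,p\,|p|^{-3},\qquad c_0=\int_\Sigma\nu_3^2 .
\end{equation}

\begin{proposition}\label{tame}
For every $m$ we have $|\G(w)|_m\le C_m(1+|w|_{m+15})$, and for $k=1,2$,
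$$|D^k\G(w)(z,\dots,z)|_m\le C_m\,|z|_{15}^{k-1}\big(|z|_{m+15}+|w|_{m+15}|z|_{15}\big).$$
On the right, norms are taken over the neighbouring shells.
\end{proposition}

\begin{proof}
Where $\chi_i=1$, the difference $H-H_i$ vanishes with the $2$-jet of the small coordinate of $\tilde q$. So by \eqref{flat} and Taylor's formula, $\mathcal I$ is, up to $O(\e^\infty)$, a sum of small quantities times smooth coefficients. The coefficients of (b) are bounded, and the others are $O((1+|q|)^Ce^{-|q|})$. Thus every normalized component of $\G$ is obtained from normalized jets of $w$ by uniformly smooth compositions and integrations over $\Sigma$. The estimates follow from the chain rule and interpolation. The number $15$ covers the order of the operator, ten derivatives along $\Sigma$, and two variations of the point $\hat y$.
\end{proof}

We shall use mollifiers $S_\beta$ at the scale $\e^\beta$, $0<\beta<1$. They are built from a partition of unity, extension operators and a kernel with many vanishing moments. Thus, for the finitely many $m$ that we need,
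\begin{equation}\label{moll}
|S_\beta z|_j\le C_j\,\e^{-\beta(j-m)_+}|z|_m,\qquad |z-S_\beta z|_j\le C\e^{\beta(m-j)}|z|_m\quad(j\le m),
\end{equation}
and likewise for sources and in Sobolev norms. To obtain the bound on the jump, we add to $S_\beta v_2$ and $S_\beta v_4$ a fixed extension of $S_\beta[v]-[S_\beta v]$, and average over $\Gamma$.

\section{Main Results}\label{Main}

The constants are chosen in the following order. First comes an absolute constant $K\ge100$, given by the proof of Theorem \ref{short}. We then set
$$\kappa=\tfrac1{100},\qquad s=15+100(2K+45),\qquad s'=s+4,\qquad N=s+2K.$$
Next we take $\alpha>0$ small, then an integer $n$ large, and finally $\tau$ small. Define
$$\Vert z\Vert=\sup_A\varpi^{-1}|z|_s,\qquad \Vert f\Vert_{(r)}=\sup_A\varpi^{-1}\sum_{j=s'}^n\e^{(1-\alpha)(j-s')}\Vert f\Vert_{H^{j+r}(A)},$$
and, for sources,
$$\Vert F\Vert_*=\Vert\e^{-1}F_0\Vert_{(0)}+\sum_{i=1}^4\Vert\rho^2\ell^{-1}F_i\Vert_{(-1/2)}+\Vert F_5\Vert_{(0)} .$$
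A bound on $\Vert F\Vert_*$ says that $F$ consists essentially of waves much longer than $\ell$. H\"older norms on $P_w$ refer to the Euclidean metric.

The first theorem gives an approximate solution and solves the linear problem for long waves.

\begin{theorem}\label{long}
There is $w_0=(\psi_0,U_0,v_0)$, independent of $\theta$ and invariant under the reflection in $\Pi$ combined with $\gamma$, with the following properties.
\begin{enumerate}
\item For all $m$, $\ |w_0|_m\le C_m$, $\ \e\Vert\psi_0\Vert_{C^m}\le C_m\tau\varpi$, and $|\G(w_0)|_m\le C_m\tau^{20}\varpi$.
\item Let $\Vert z\Vert\le\tau^{10}$, $w=w_0+z$ and $\bar w=w_0+S_\kappa z$. For every source $F$ with $\Vert F\Vert_*\le1$ there is $z'$ with $\Vert z'\Vert\le C$ such that, on every shell,
$$\Vert\langle D\G(\bar w)z'-F\rangle_w\Vert_{C^1}\le\e^{N+1}.$$
\end{enumerate}
\end{theorem}

The second theorem trades an arbitrary, but very small, error for a long-wave source. Let $J_w$ be the Jacobi operator of $P_w$.

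\begin{theorem}\label{short}
Let $w=w_0+z$ with $\Vert z\Vert\le\tau^{10}$, and let $f$ be a function on $P_w$ with $\Vert f\Vert_{C^{0,1/2}}\le\e^N$ on every shell. Then there are a function $u$ and a source $F$ such that
$$\langle F\rangle_w-J_wu=f,\qquad \Vert u\Vert_{C^{2,1/2}}\le\e^{N-K}\ \text{on every shell},\qquad \Vert F\Vert_*\le\tau^{20}.$$
\end{theorem}

Together they give exact solutions.

\begin{theorem}\label{exist}
For all small $\tau$ there are $z$ with $\Vert z\Vert\le\tau^{10}$, and a function $u$ on $P_{w_0+z}$ with $\Vert u\Vert_{C^{2,1/2}}\le\e^{2N/3}$ on every shell, such that the normal graph of $u$ is minimal.
\end{theorem}

\section{Corollaries}\label{Cor}

The first corollary shows that, in every dimension $m>2$, inequality \eqref{ends} and the one-end theorem fail if the decay of the curvature is replaced by embeddedness, trivial topology and finite volume growth.

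\begin{corollary}\label{c1}
For every $m\ge3$ there is a properly embedded minimal hypersurface $P\subset\R^{m+1}$, diffeomorphic to $\R^m$, with $\mathcal E(P)=1$ and $\Theta(P)=3$.
\end{corollary}

The second one answers question (2) of the Introduction.

\begin{corollary}\label{c2}
There are infinitely many pairwise non-similar, properly embedded minimal hypersurfaces of $\R^4$ which are diffeomorphic to $\R^3$ and have $\Theta=3$.
\end{corollary}

\begin{remark}
We do not know whether there are non-flat contractible embedded examples in $\R^4$ with $\Theta<3$, or with $\Theta<\infty$ and bounded curvature.
\end{remark}

\section{Proof of Theorem \ref{long}}\label{Long}

\subsection{The elliptic part of the linearization}
Consider a variation $(0,\dot U,\dot v)$ of $w$, and put $b=[\dot v]/\ell$. We write dots for terms which, in normalized variables, carry a factor $p-p_0$, a factor $\e R^C$, or an operator $R^C\D$ acting on $\dot U$, $b$ or $\partial\dot v$. Then $D\G_i=J_i\dot v_i+\cdots$ for $1\le i\le4$. We claim that
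\begin{equation}\label{lin}
D\G_0=-J(\dot U+b\cdot\varsigma)+\mathsf B\dot v+\cdots,\qquad \int_\Sigma(\nu_2,\nu_1)\,\mathsf B\dot v=2\pi[\partial_\perp\dot v].
\end{equation}
Here $\mathsf B$ is, at each $x$, a linear map of the $1$-jets of the $\dot v_i$ at $x$, bounded in the normalized norms.

To see this we go through the list of small quantities. Up to dots, their coefficients may be computed in the situation \eqref{flat} with $p=p_0$. The quantities (a) do not vary, and (b) gives $-J\dot U$. The variations of (c), (d) and (e) reduce to three contributions.

First, $\dot a_2k_j$ changes the metric of $Z$ by an amount independent of $Q$. The effect is symmetric, so it is orthogonal to $\nu_1$ and $\nu_2$.

Second, the derivatives of $\dot v_i$ along $Z$ agree with those of $\dot a$, and together they shear the leaf. The effect is a combination of the functions $J(\phi\nu_j)=2\nabla\phi\cdot\nabla\nu_j$, $j=1,2$. These are odd in $\phi$, so they too are orthogonal to $\nu_1$ and $\nu_2$.

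Third, the $i$-th end receives an offset $b_i'$ and a slope $c_i$. For $i=1,2$ the effect is $-J(\chi_i(b_i'+c_iq_1)\nu_2)$, with $c_i=\partial_{y_1}\dot v_i+\dot a_1\partial_{y_1}^2g$. For $i=3,4$ it is $-J(\chi_i(b_i'+c_iq_2)\nu_1)$, with $c_i=\partial_{y_2}\dot v_i$. The part of the offsets due to $b$ gives $-J(b\cdot\varsigma)$, and the rest is bounded by the $1$-jets of $\dot v$. By Green's formula, the integrals of this contribution against $\nu_2$ and $\nu_1$ are $2\pi(c_2-c_1)$ and $2\pi(c_4-c_3)$. The terms in $g$ cancel, and \eqref{lin} follows.

Consequently we can solve the \emph{model system}
\begin{equation}\label{model}
-J(U+b\cdot\varsigma)+\mathsf Bv=F_0,\qquad J_iv_i=F_i,\qquad [v]=f
\end{equation}
for $(U,b,v)$. We find $v$ from Proposition \ref{wings}, with $2\pi[\partial_\perp v]=\int(\nu_2,\nu_1)F_0$. Then we find $(U,b)$ at each $x$ from Proposition \ref{cell}.

\subsection{The approximate solution}\label{base}
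We work with objects which have the symmetries required of $w_0$. Then $v_3=v_4=0$, $a_1=0$ and $[v]=0$. In this class, the solution of \eqref{model} with $f=0$ has $b=0$, the map $\mathsf B$ does not depend on $w$, and $\chi_3,\chi_4$ play no role. All bounds in this subsection are in normalized variables and hold for all derivatives in $x$.

We have $\G(0)=O(1)$. Solve \eqref{model} with the source $-\G(0)$ and $\mu=1/2$. This gives $(U,v)=O(1)$, for which $\G_0,\dots,\G_4$ are $O(\e R^C)=O(\tau^{3/4}\varpi)$. By \eqref{flat}, $\G_5=O(\e)=O(\tau\varpi)$.

Now repeat the following two steps. First add to $\psi$ the odd solution of $2c_0(\e\dot\psi_t)_t=\G_5$ for which $\e\dot\psi_t$ vanishes at $t=\pm\infty$. It exists because $\G_5$ is odd. Then correct $(U,v)$ by solving \eqref{model} with the new residual and $\mu=7/8$. By \eqref{flat}, \eqref{lin} and Proposition \ref{tame}, each round multiplies the residual by $O(\tau^{3/4})$. The first correction of $\e\psi$ is $O(\tau\varpi)$, and the later ones are smaller. After thirty rounds we have (1).

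At this point $|a_2|\le C\ell$. We now fix $\chi_3$ and $\chi_4$ with supports so far out that $v_3$ and $v_4$ are evaluated only in their wings, for every $w$ with $|w-w_0|_0\le\frac12$.

\subsection{Reduction to a scalar equation}
We turn to (2). Call a coefficient \emph{moderate} if its derivatives of each order $j$ are $O(\e^{-\kappa(j-s'-2)_+})$. By Leibniz's rule, multiplication by such a coefficient is bounded in the norms $\Vert\cdot\Vert_{(r)}$, $|r|\le\frac32$. We have $\tau^{10}\varpi\le\e^{1/4}$ and $\frac14-21\kappa=\frac1{25}$. So by \eqref{moll}, the normalized $15$-jet of $\bar w$ is moderate, and so is the $3$-jet of $\e^{-1/25}(p-p_0)$.

Let $T=S_{1-\alpha/2}$. In these norms $\e^{-\alpha/2}\D T$ is bounded. Moreover, if $\Vert f\Vert_{(r)}\le1$, then $(1-T)f=O(\e^{\alpha n/2-j})$ in $H^{j+r}$. For large $n$ such terms are \emph{negligible}, that is, they fit in the error allowed in (2). So we may insert $T$ next to any $\D$. Call an operator \emph{small} if its norm tends to $0$ with $\tau$. We measure $Y=(U,b,v)$ by
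$$\Vert\e^{-1}U\Vert_{(0)}+\Vert\e^{-1}b\Vert_{(0)}+\Vert\ell^{-1}v\Vert_{(3/2)}.$$
Then the dots in \eqref{lin} become small operators; for the values of $v$ at $\hat y$ we use the trace theorem. The solution operator of \eqref{model}, with $\mu=7/8$ and with $f$ measured by $\Vert\ell^{-1}f\Vert_{(1)}$, is bounded.

Now we also vary the phase. From here on $\psi$ denotes its variation, and $\omega=\D\psi$ is the variation of $p$. We measure it by $\Vert\omega\Vert_{(0)}$.

In the situation \eqref{flat}, the linearization of $\G_0$ in $(U,p)$ has the form $\mathsf M(p,\D)\dot U+\mathsf K(p,\D)\omega$, with
$$\mathsf M(p,0)=-|p|J,\qquad \mathsf K(p,0)=0 .$$
The operator $\mathsf M$ preserves symmetric functions, and the coefficients of $\mathsf K$ are symmetric elements of $\mathbb F_{3/4}$. By Proposition \ref{cell}, for constant $p$ there is a unique formal power series $\mathsf U(p,\D)$, with symmetric coefficients in $\mathbb U_{3/4}$, such that $\mathsf M\mathsf U+\mathsf K=0$. It has no constant term.

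With $\dot U=\mathsf U\omega$, the variation of $\mathcal J$ is $\mathsf A(p,\D)\omega$ for a real matrix series $\mathsf A$. By \eqref{flat},
$$\mathsf A(p_0,0)=c_0\operatorname{diag}(-2,1).$$
The symmetry $(x,\phi)\mapsto(-x,-\phi)$ of the situation \eqref{flat} preserves $p$ and $\mathcal J$ and reverses $\D$. Hence $\mathsf A$ is \emph{even} in $\D$. We truncate all series at an order $n_1>4/\alpha$, so that $\D^{n_1}T=O(\e^2)$.

Substitute $\dot U=\mathsf U(p,\D)T\omega+U$ in $D\G(\bar w)$. In $D\G_0$ the terms of order $1$ in $\omega$ cancel. What remains is $\e$ times a bounded operator applied to $\omega$. Indeed, the coefficient of $\omega$ itself is $O(\e)$, as in Proposition \ref{tame}, and the other terms carry $\e R^C\D T$. The variation of $\mathcal J$ is $\mathsf A\omega$ plus $\e R^C$ times a bounded function of $(Y,\omega)$. The divergence of the latter term is small.

We regard $b$ as an independent unknown, and we impose $[v]=\ell\,Tb$, where the right-hand side is small. Up to negligible terms the problem becomes
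\begin{equation}\label{tri}
\begin{aligned}
\text{(model operator)}\,Y+\text{(bounded)}\,\omega+\text{(small)}\,Y&=(F_0,\dots,F_4,0),\\
\dv(\mathsf A(p,\D)\omega)+\text{(small)}(Y,\omega)&=F_5 .
\end{aligned}
\end{equation}
This system is triangular up to small operators. By a Neumann series, it is enough to find a bounded right inverse of $\psi\mapsto\dv(\mathsf A\omega)$, up to small and negligible terms.

\subsection{The wave equation for the phase}
The polynomial $\xi\cdot\mathsf A(p,\xi)\xi$ in $\xi=(\xi_1,\xi_2)$ is real and even, and its coefficient of $\xi_1^2$ is not zero. Dividing successively by its quadratic part, we write it, up to order $n_1$, as
$$\mathsf e(p,\xi)\,\big(\xi_1^2+\beta_1(p,\xi_2^2)\,\xi_1\xi_2+\beta_2(p,\xi_2^2)\,\xi_2^2\big).$$
The polynomials $\mathsf e,\beta_1,\beta_2$ are real, and their values at $(p_0,0)$ are $-2c_0$, $0$ and $-\frac12$. In $\beta_j$, replace $\xi_2^2$ by the operator $M$ which multiplies $e^{im\theta}$ by $-\e^2m^2\vartheta(\e^{1-\alpha/2}|m|)$. It differs negligibly from $\e^2\partial_\theta^2$. Put
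$$\mathsf P\psi=(\e\psi_t)_t+\e\beta_1\psi_{t\theta}+\e\beta_2\psi_{\theta\theta}.$$

Apart from truncation errors, $\dv(\mathsf A\omega)-\mathsf e(p,\D)\mathsf P\psi$ consists of terms in which a derivative falls on $p$ or on $\e$. Each of them is $\omega$ times $p-p_0$, $\partial p$ or $\e$, or else contains $\D\omega$. So the difference is small. The operator $\mathsf e(p,\D)+2c_0$ is also small. It remains to solve $\mathsf P\psi=f$ with $\Vert\omega\Vert_{(0)}\le C\Vert f\Vert_{(0)}$.

First project the equation on the non-constant Fourier modes, and solve for these modes with zero Cauchy data at $t=0$. The constant mode of $\psi$ does not enter this problem. For $\tilde\psi=\e^{1/2}\psi$ the equation reads
$$\tilde\psi_{tt}+\beta_1\Big(\tilde\psi_{t\theta}-\frac{\e'}{2\e}\tilde\psi_\theta\Big)+\beta_2\tilde\psi_{\theta\theta}-\Big(\frac9{16}+O(\rho^{-4})\Big)\tilde\psi=\e^{-1/2}f .$$
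With norms in $L^2(S^1)$, let
$$\mathsf E^2=\Vert\tilde\psi_t\Vert^2-\operatorname{Re}(\beta_2\tilde\psi_\theta,\tilde\psi_\theta)-\tfrac9{16}\Vert\tilde\psi\Vert^2 .$$
By $\Gamma$-invariance only modes with $|m|\ge2$ occur. Since $m^2/2\ge2>9/16$, $\mathsf E$ is comparable to $\e^{-1/2}\Vert\omega\Vert$. The operators $M$, $\partial_tM$ and $[M,c]\partial_\theta$, for $c$ bounded in $C^2$, have norm $O(\e^\alpha)$. As the coefficients are real, integration by parts gives
$$|\mathsf E'|\le C\rho^{-\alpha}\mathsf E+C\e^{-1/2}\Vert f\Vert .$$
This gives existence by Galerkin's method. Since $\rho^{-\alpha}$ is integrable in $t$, it also gives
\begin{equation}\label{duh}
\Vert\omega(t)\Vert\le C\Big|\int_0^t\Big(\frac{\rho(t')}{\rho(t)}\Big)^{3/4}\Vert f(t')\Vert\,dt'\Big| .
\end{equation}
As $3/4>3/8$, this inequality preserves each of the weights $\varpi\e^{-(1-\alpha)(j-s')_+}$.

Apply $\partial_\theta^j$ to the equation and argue by induction on $j\le n$. A term with exactly one derivative on the coefficients is absorbed in $C\rho^{-\alpha}\mathsf E$. A term with $i\ge2$ derivatives on them involves $\partial_\theta^{j-i+1}\omega$. It is an admissible right-hand side, because $(i-s')_++(j-i+1-s')_+\le(j-s')_+$. Derivatives in $t$ are then obtained from the equation.

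The constant mode $\psi^0$ must satisfy
$$(\e\psi^0_t)_t=\frac1{2\pi}\int\big(f-\e\beta_1\psi_{t\theta}-\e\beta_2\psi_{\theta\theta}\big)\,d\theta .$$
After an integration by parts in $\theta$, the right-hand side is bounded by $f$ and by the part of $\omega$ already estimated. It is odd in $t$, so we can integrate it from infinity. This gives the required right inverse. Integrating $\omega/\e$ from $x=0$ also gives $|\e\psi|\le C\varpi$.

Thus \eqref{tri} has a bounded solution. Put $z'=(\psi,\mathsf UT\omega+U,v)$. Since $\mathsf U$ has no constant term, $\e^{-1}\mathsf UT\omega$ is $O(\varpi)$ in $H^{s'-1}$. Also $[v]=\ell\,Tb$. Sobolev's embedding now gives $\Vert z'\Vert\le C$. \qed

\section{Proof of Theorem \ref{short}}\label{Short}

We argue by duality, and we impose no symmetry on test functions or sources. For $\varphi\in C^2_c(P_w)$ and a shell $A$, let $\mathcal O_A(\varphi)$ be the supremum of $|\int_{P_w}\varphi\langle F\rangle_w|$ over the sources $F$ supported in $A$ whose normalized components have $H^j$ norm at most $\e^{-(1-\alpha)j}$ for all $j\le n$.

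Fix a shell $A$, let $h$ be the value of $\e$ on it, and put
$$\sigma=h^{7\alpha},\qquad L=h^{-3\alpha},\qquad \delta=\tau\varpi|_A .$$
Thus $h\le\delta\le h^{1/4}$. Let $A^*$ be the union of the shells on which $\sigma^4\le\e/h\le\sigma^{-4}$. We shall prove that, for an absolute constant $K_1$,
\begin{equation}\label{obs}
\begin{gathered}
\Vert\varphi\Vert_{L^2(A)}\le h^{-3}\mathcal A+h^{1/5}\Vert\varphi\Vert_{L^2(A^*)},\\
\text{where}\quad\mathcal A=h^{-K_1}\sum_{A'\subset A^*}\big(\Vert J_w\varphi\Vert_{L^2(A')}+\mathcal O_{A'}(\varphi)\big).
\end{gathered}
\end{equation}

In the proof we measure $\varphi$ in units in which $\ell=1$ on $A$. This only changes $K_1$. The sign $\lesssim$ allows a factor $C\sigma^{-C'}$ with $C'$ independent of $\alpha$. For small $\alpha$, such a factor is beaten by any fixed power of $h$. Put
$$\mathcal B=\mathcal A+(h^{10}+h\tau^9\delta)\Vert\varphi\Vert_{L^2(A^*)} .$$
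All cutoffs below are supported well inside $A^*$. There, interior estimates give $\Vert\varphi\Vert_{H^2}\lesssim\Vert\varphi\Vert_{L^2(A^*)}+\mathcal A$.

Call a function \emph{slow} if its derivatives of each order $j$ are $O(h^{-5}\e^{-(1-\alpha)j})$. Let $F$ be a source whose components are sums of terms $fc$, where $f$ is slow and $|\partial^jc|\lesssim h^{-10-4j/5}$ for $j\le s-15$. Then
\begin{equation}\label{slow}
\Big|\int\varphi\,\langle F\rangle_w\Big|\lesssim\mathcal B .
\end{equation}
Indeed, replacing $c$ by $S_{1-\alpha}c$ makes an error $O(h^{100})$, and the resulting source is controlled by the $\mathcal O_{A'}$.

\subsection{The wings}
Cover the part of $P_w$ outside $\{|q|<L\}$ by balls of radius $L/4$, in graph coordinates and in units of the local value of $\ell$. On such a ball $\ell^2J_w$ is a small perturbation of the Laplacian. Its coefficients agree with their Taylor polynomials of degree $20$ up to $O(h^{15})$.

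Let $\beta$ be a cutoff adapted to the ball, and let $\Lambda=\vartheta(h^{-2\alpha}|D|)$. If $\Vert f\Vert_{L^2}\le1$, then $\beta\Lambda f$ is slow. So \eqref{slow} gives $\Vert\Lambda\beta\varphi\Vert\lesssim\mathcal B$. On the support of $1-\Lambda$ our operator is elliptic, as a semiclassical operator on the ball with parameter $(Lh^{2\alpha})^{-1}=h^\alpha$. The elliptic parametrix gives
$$\Vert(1-\Lambda)\beta\varphi\Vert_{H^2}\le Ch^{-4\alpha}\Vert\ell^2J_w\varphi\Vert+Ch^{10}\Vert\varphi\Vert_{H^2}.$$
Summing over the balls, $\Vert\varphi\Vert_{H^2}\lesssim\mathcal B$ outside $\{|q|<L\}$.

We may therefore replace $\varphi$ by $\vartheta(|q|/L)\varphi$, keeping the same $\mathcal B$. The new function is supported in $|q|\le2L$ and satisfies $\Vert\ell^2J_w\varphi\Vert\lesssim\mathcal B$.

\subsection{Lifting to $Z\times\Sigma$}
We use the coordinates $(\zeta,\theta,Q)$ and the measure $h^{-1}d\zeta\,d\theta\,dA_\Sigma$, and we write $D=-i\partial$. The norm $\Vert\cdot\Vert_j$ contains $j$ derivatives among $\nabla^\Sigma$, $\partial_\zeta$ and $h\partial_\theta$.

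The product of $d\mathsf c$ with the volume element of the leaves is $\tau^2\mathsf m\,d\zeta\,d\theta\,dA_\Sigma$, with $|\mathsf m-1|\lesssim\delta$. Let $\hat J$ be the Jacobi operator acting along the leaves. Then $\Lc_w=-\ell\,\mathsf m\,\hat J\,\ell$ is symmetric. To leading order a leaf is given by $\zeta=\phi+\text{const}$, so its gradient in the directions of $\Sigma$ is $\nabla^\Sigma+\nabla\phi\,\partial_\zeta$. Therefore
$$\Lc_w=\Lc(D_\zeta)+\e^2D_\theta^2+\mathsf R .$$
Here $\mathsf R$ is symmetric and of second order in the above derivatives. Its coefficients are $\lesssim\delta$, together with their derivatives in $x$ of order at most $s-15$.

Let $\Lc^e$ be the average of $\Lc_w$ under $\gamma$. The operator $\Lc_{w_0}$ commutes with $\gamma$ and with $\partial_\theta$. Changing $\psi$ does not destroy the first property, and $(U,v)$ enters only through the small quantities. Hence:
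\begin{equation}\label{almost}
\begin{gathered}
\text{the coefficients of $\Lc_w-\Lc^e$ are $\lesssim h\tau^9\delta$,}\\
\text{and those of $\Lc^e-\Lc_{w_0}$ are $\lesssim\tau^9\delta$.}
\end{gathered}
\end{equation}

Let $\Psi$ be $\ell^{-1}\varphi$ times the Dirac mass at $\mathsf c=0$, and let $\Psi^e=\Psi+\gamma^*\Psi$. Since $\Lc_w$ acts along the leaves, $\Lc_w\Psi$ is $-\ell\,\mathsf m\,J_w\varphi$ times the same Dirac mass.

A \emph{cutoff} will be an operator $\mathsf a=a_1(t)a_2(D_\zeta)a_3(hD_\theta)$, where $a_2$ is supported in $[-2,2]$ and the $a_i$ vary on scales $\gtrsim1$. We describe its support in terms of $t$, the frequency $\xi$ dual to $\zeta$, and $\eta=\e(t)m$, where $m$ is dual to $\theta$.

For fixed $(\theta,Q)$, $\Psi$ is a sum of well separated atoms in $\zeta$. Modulo $\partial_\zeta$, all our derivatives are tangent to the leaves. Using \eqref{almost}, we get
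$$\Vert\mathsf a\Psi\Vert_2\lesssim\Vert\varphi\Vert_{H^2},\qquad \Vert\mathsf a\Lc_w\Psi\Vert+\Vert\mathsf a\Lc^e\Psi^e\Vert\lesssim\mathcal B .$$
Each term in the expansion of a commutator with $\mathsf a$ gains a factor $\lesssim h$. So if $\mathsf a'$ is a cutoff equal to $1$ near the support of $\mathsf a$, then
\begin{equation}\label{comm}
\Vert\Lc^e\mathsf a\Psi^e\Vert\lesssim\mathcal B+h\Vert\mathsf a'\Psi^e\Vert_2,
\end{equation}
and likewise for $\Lc_w$ and $\Psi$. Below we omit the tails $O(h^\infty)\Vert\varphi\Vert_{H^2}$ which arise because $a_1$ and $a_2$ do not commute.

\subsection{Non-resonant frequencies and long waves}
Let
$$\mathcal C=\{(\xi,\eta):\eta^2+\lambda(\xi)=0\}\cup(\Z\times\{0\}).$$
Call $(\xi,\eta)$, with $|\xi|\le3/2$, \emph{good} if it is at distance at least $\sigma^2$ from $\mathcal C$, or at most $\sigma$ from $\Z\times\{0\}$. We claim that
\begin{equation}\label{good}
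\Vert\mathsf a\Psi^e\Vert_2\lesssim\mathcal B\quad\text{if $\mathsf a$ is supported at good points.}
\end{equation}
By a partition into $\lesssim1$ pieces, we may treat the two cases separately and assume that $a_1$ has support of length $\sigma^{20}$.

In the first case, Proposition \ref{band} shows that $\Lc(\xi)+\eta^2$ has an inverse of norm $O(\sigma^{-4})$ on $\gamma$-invariant functions. Freezing $\e$ and absorbing $\mathsf R$, we get $\Vert\mathsf a\Psi^e\Vert_2\lesssim\Vert\Lc^e\mathsf a\Psi^e\Vert$. Now apply \eqref{comm} to a chain of twelve nested cutoffs.

In the second case $(\xi,\eta)$ is near $(j,0)$, with $j\in\{0,\pm1\}$. Let $V=\mathsf a\Psi$. From \eqref{coer} and Poincar\'e's inequality on $\{|q|\le2L\}$,
$$\Vert V\Vert_2\le CL^2\Vert\Lc(j)V\Vert+CL\sum_l\Big\Vert\int_\Sigma e^{ij\phi}Ve_l\Big\Vert .$$
We have $\Vert(\Lc_w-\Lc(j))V\Vert\le C\sigma\Vert V\Vert_2$ and $\sigma L^2=h^\alpha$. So we may replace $\Lc(j)$ by $\Lc_w$.

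To estimate the last sum, pair a term with a function $f(x)$ of norm $1$. The result is the integral over $P_w$ of $\varphi\,(\mathsf a^tf)\,e^{ij\phi}e_l/(\ell\mathsf m)$, where $\mathsf a^t$ is the transpose. On $P_w$,
$$(\mathsf a^tf)\,e^{ij\phi}=\big(e^{ij\zeta}\mathsf a^tf\big)\,e^{ij(\theta+\psi+\phi-\tilde\phi)} .$$
The first factor on the right is slow. The second is a coefficient of the kind allowed in \eqref{slow}, because the derivatives of $\psi$ are $O(\e^{-3/4})$. Let $G(x,Q)$ be their product with $e_l/(\ell\mathsf m)$. Up to $O(h^\infty)$ we have $G=\langle F\rangle_w$, where $F_0$ is the projection of $\ell G$ along $e_*$, $F_5=\e^{-1}\int\ell G\Omega$, and the other components vanish. So the sum is $\lesssim\mathcal B$. A chain of nested cutoffs again gives \eqref{good}.

\subsection{Resonant frequencies}
Choose a cutoff $\mathsf b=b_1(t)b_2(D_\zeta)b_3(hD_\theta)$ which equals $1$ where
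$$\sigma^3\le\e/h\le\sigma^{-3},\qquad 1-|\xi|\ge2\sigma^2,\qquad \sigma^2\le|hm|\le\sigma^{-1},$$
and is supported where these inequalities hold up to a factor $2$. Put $V=\mathsf b\Psi^e$.

On the curve $\eta^2+\lambda(\xi)=0$, the numbers $|\eta|$ and $\dist(\xi,\pm1)$ are comparable. So every point with $\dist(\xi,\pm1)\le C\sigma^2$, with $|\eta|\le C\sigma^2$, or with $|\eta|\ge\sigma^{-1/2}$ is good. In particular, the parts of $[\Lc^e,\mathsf b]$ due to $b_1$ and $b_2$ are supported at good points. The part due to $b_3$ is $\lesssim h\tau^9\delta$, by \eqref{almost}. Hence
\begin{equation}\label{LV}
\Vert\Lc^eV\Vert\lesssim\mathcal B .
\end{equation}
Ellipticity along $\Sigma$ gives $\Vert V\Vert_2\lesssim\mathcal B+\Vert V\Vert$.

Let $V_\perp=(1-E(D_\zeta))V$. On $V_\perp$ we have $\Lc(D_\zeta)\ge0$ and $\e^2D_\theta^2\gtrsim1$. The commutator of $E(D_\zeta)$ with $\e^2D_\theta^2$ is $\lesssim h$. Pairing $\Lc^eV$ with $V_\perp$ therefore gives
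\begin{equation}\label{perp}
\Vert V_\perp\Vert_1\lesssim\mathcal B+\delta\Vert V\Vert .
\end{equation}

Now we use the skew-symmetric operator $\mathsf X=\zeta\partial_\zeta+\frac12$. Since $\e_t=-\frac32\e\tanh2t$,
\begin{equation}\label{virial}
2\operatorname{Re}(\Lc^eV,\mathsf XV)=\Big(\big(D_\zeta\Lc'(D_\zeta)+3\zeta\e\tanh(2t)\,\e^2D_\theta^2+[\mathsf R^e,\mathsf X]\big)V,V\Big),
\end{equation}
where $\mathsf R^e$ is the average of $\mathsf R$. The left-hand side is $\lesssim h^{-1}\mathcal B\Vert V\Vert$. Note that $\zeta\e$ is comparable to $\tanh t$. Put
$$\mathsf n^2=\Vert D_\zeta V\Vert^2+\Vert\tanh(t)V\Vert^2 .$$

Consider the three terms on the right of \eqref{virial}. For the first, we have $E\Lc'E=\lambda'E$, and $\xi\lambda'(\xi)\gtrsim\xi^2$ on the support of $b_2$, by Proposition \ref{band}. So this term controls $\Vert D_\zeta V\Vert^2$, up to an error $\lesssim\mathsf n\Vert V_\perp\Vert_1$. The second term is $\gtrsim\Vert\tanh(t)V\Vert^2$. In the third, each summand either contains $\partial_\zeta$ or has a coefficient of the form $\zeta\e\,\partial_tc$. After an integration by parts it is $\lesssim\delta(\mathsf n+h\Vert V\Vert)\Vert V\Vert_2$. With \eqref{perp} we conclude that
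\begin{equation}\label{mourre}
\mathsf n^2\lesssim h^{-1}\mathcal B\Vert V\Vert+\mathcal B^2+\delta^2\Vert V\Vert^2 .
\end{equation}

If the support of $b_1$ misses $\{|t|\le1\}$, then $\mathsf n\ge c\Vert V\Vert$, and $\Vert V\Vert\lesssim h^{-1}\mathcal B$.

Otherwise we are near the waist of the catenoid, and $h\le\delta\le\tau\lesssim h$. Since $|\tanh t|\ge c\min(1,\tau|\zeta|)$, the uncertainty principle gives $\mathsf n^2\ge c\tau\Vert V\Vert^2$. This still absorbs the last term of \eqref{mourre}, and $\Vert V\Vert\lesssim h^{-2}\mathcal B$.

By the definition of $\mathcal B$, in both cases
\begin{equation}\label{Vfinal}
\Vert V\Vert+\mathcal B\lesssim h^{-2}\mathcal A+h^{1/4}\Vert\varphi\Vert_{L^2(A^*)} .
\end{equation}

\subsection{Return to $P_w$ and duality}
We use Ingham's inequality \cite{In}: if $\zeta_{k+1}-\zeta_k\ge d$ and $r>\pi/d$, then
$$\int_{-r}^r\Big|\sum_kc_ke^{i\zeta_k\xi}\Big|^2d\xi\ge c\,r\Big(1-\frac{\pi^2}{r^2d^2}\Big)\sum_k|c_k|^2 .$$
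For fixed $(\theta,Q)$, the atoms of $\Psi^e$ are at mutual distance at least $\pi-C\delta$. We may thus take $r=1+\sigma^2$. Let $a_1$ be a cutoff equal to $1$ near $A$. Let $a_2$ be equal to $1$ on $[-r,r]$ and supported in $|\xi|\le1+2\sigma^2$. Then
$$\Vert\varphi\Vert_{L^2(A)}\lesssim\Vert a_2(D_\zeta)a_1(t)\Psi^e\Vert\lesssim\Vert V\Vert+\mathcal B,$$
because $a_2a_1(1-\mathsf b)$ is supported at good points. With \eqref{Vfinal}, this proves \eqref{obs}.

Multiply \eqref{obs} by $h^N$ and sum over the shells. The set $A^*$ contains $O(|\log h|)$ shells, on which $\e^N$ varies by a factor at most $\sigma^{-8N}$. If $\alpha$ is small the last term is absorbed, and
$$\sum_A\e^N\Vert\varphi\Vert_{L^2(A)}\le\sum_A\e^{N-K_1-4}\big(\Vert J_w\varphi\Vert_{L^2(A)}+\mathcal O_A(\varphi)\big).$$
Our function $f$ satisfies $\Vert f\Vert_{L^2(A)}\le\e^{N-2}$. Use the last inequality with $N-2$ in place of $N$, and apply the Hahn--Banach theorem to $\varphi\mapsto\int f\varphi$. We obtain $u$ and $F$ with $\langle F\rangle_w-J_wu=f$ weakly. On each shell they satisfy, with $F$ normalized,
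$$\Vert u\Vert_{L^2}\le C\e^{N-K_1-6},\qquad \Vert F\Vert_{H^j}\le C\e^{N-K_1-6-(1-\alpha)j}\quad(j\le n).$$
Sobolev's embedding and Schauder's estimates at the scale $\ell$ lose only an absolute power of $\e$. So $\Vert u\Vert_{C^{2,1/2}}\le\e^{N-K}$ for an absolute constant $K\ge K_1+100$. Since $N=s+2K$, we also have $\Vert F\Vert_*\le\tau^{20}$. Finally, we average $u$ and $F$ over $\Gamma$. \qed

\section{Proof of Theorem \ref{exist}}\label{Fix}

Let $\mathcal S$ be the set of $\Gamma$-invariant pairs $(z,\mathbf V)$, where $\Vert z\Vert\le\tau^{10}$ and $\mathbf V$ is a vector field on $\R^4$ with $\Vert\mathbf V\Vert_{C^{2,1/2}}\le\e^{3N/4}$ on every shell. This set is convex, and it is compact for locally uniform convergence. Given a pair in $\mathcal S$, put
$$w=w_0+z,\qquad \bar w=w_0+S_\kappa z,\qquad u=\mathbf V\cdot\Nb\ \text{ on } P_w .$$
Then $\Vert u\Vert_{C^{2,1/2}}\le\e^{2N/3}$. By \eqref{Hw}, the mean curvature of the normal graph of $u$ is
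\begin{equation}\label{total}
\langle D\G(\bar w)z+\mathcal N\rangle_w-J_wu+\mathcal R,\qquad \mathcal N=\G(w)-D\G(\bar w)z .
\end{equation}
Here $\mathcal R$ collects the error in \eqref{Hw} and the terms at least quadratic in $u$. Thus $\Vert\mathcal R\Vert_{C^{0,1/2}}\le\e^{N+1}$.

We split $\mathcal N=\G(w_0)+\mathcal N_1+\mathcal N_2$, with
\begin{align*}
\mathcal N_1&=\G(\bar w)-\G(w_0)-D\G(\bar w)S_\kappa z,\\
\mathcal N_2&=\G(w)-\G(\bar w)-D\G(\bar w)(z-S_\kappa z).
\end{align*}
By Taylor's formula, Proposition \ref{tame} and \eqref{moll},
$$|\mathcal N_1|_j\le C_j\tau^{20}\varpi^2\e^{-\kappa(j+15-s)_+},\qquad |\mathcal N_2|_{s-15}\le C\e^{\kappa(s-15)}=C\e^{2K+45}.$$
Since $\varpi\e^{-19\kappa}\le\tau^{-1/4}$, the source $F^0=\G(w_0)+\mathcal N_1+S_{1-\alpha}\mathcal N_2$ satisfies $\Vert F^0\Vert_*\le C\tau^{19}$. If $\alpha s\le1$, then $|(1-S_{1-\alpha})\mathcal N_2|_1\le C\e^{N+28}$. Hence
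$$\langle\mathcal N\rangle_w+\mathcal R=\langle F^0\rangle_w+f^0,\qquad \Vert f^0\Vert_{C^{0,1/2}}\le2\e^{N+1}.$$

Consider the linear equation
\begin{equation}\label{fix}
\langle D\G(\bar w)z'\rangle_w-J_w(\mathbf V'\cdot\Nb)=-\langle\mathcal N\rangle_w-\mathcal R\quad\text{on }P_w .
\end{equation}
Apply Theorem \ref{long} to $-F^0$. The remaining error is at most $\e^N$. Apply Theorem \ref{short} to this error, and Theorem \ref{long} to the source it produces. The new error is smaller by a factor $\tau$, so we can repeat the process and sum. We obtain $z'$ with $\Vert z'\Vert\le C\tau^{19}$, and a function $u'$ with $\Vert u'\Vert_{C^{2,1/2}}\le2\e^{N-K}$. The hypersurface $P_w$ has a tubular neighbourhood of width $c\ell$, so $u'\Nb$ extends to an invariant field $\mathbf V'$ of norm at most $\e^{N-K-5}$. Therefore \eqref{fix} has a solution $(z',\mathbf V')\in\mathcal S$.

Assign to $(z,\mathbf V)$ the set of all solutions of \eqref{fix} in $\mathcal S$. This set is non-empty and convex. The assignment has closed graph. Indeed, convergence in $\mathcal S$ implies local $C^5$ convergence of $z$ and local $C^2$ convergence of $\mathbf V$, so \eqref{fix} passes to the limit at every point. By the Kakutani--Fan--Glicksberg theorem \cite{Gl}, such an assignment on a compact convex subset of a locally convex space has a fixed point. At a fixed point, \eqref{total} vanishes. \qed

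\section{Proof of Theorem \ref{main} and the Corollaries}\label{End}

\subsection{Proof of Theorem \ref{main}}
Let $P_\tau$ be the graph given by Theorem \ref{exist}, and let $w=w_0+z$. Since $u$ is much smaller than $\ell$, $P_\tau$ is properly embedded and diffeomorphic to $P_w$. So it is complete, and it is smooth by elliptic regularity.

In each shell, the part $|q|\le4R$ has volume $O(\ell R\rho^2)$, and at the scale $\ell$ it is close to the product of Scherk's surface with a line. The rest consists of graphs over the wings, of height $O(\ell)$ and slope $O(\e)$. This gives (3) and (4), and also
$$\Theta(P_\tau)=\Theta(\Kc)+\Theta(\Pi)=3 .$$

It remains to prove (1). Fix a large constant $q_*$, and let $\Sigma_*=\Sigma\cap\{|q|\le q_*\}$, which is a sphere with four holes. Put $\zeta'=\zeta+\psi$. Since $|\partial_\zeta\psi|<1/2$, the map
$$\Xi:(\zeta,\theta)\longmapsto(\zeta',\Phi)=(\zeta',\theta+\zeta')$$
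is a diffeomorphism of $\R\times S^1$. This is where we use that the spiral advances by exactly one period at each turn.

The part $|q|\le q_*$ of $P_w$ is $\{(x,Q):\Phi(x)=\tilde\phi(x,Q)\}$. For each $x$, the map $Q\mapsto(\tilde q,\tilde\phi)$ is an embedding close to the inclusion. Scaling $U$ to zero is therefore an isotopy of properly embedded hypersurfaces, and we may assume $\tilde\phi=\phi$. Then $(x,Q)\mapsto(\zeta',Q)$ is a diffeomorphism of this part onto $\R\times\Sigma_*$, with inverse given by $x=\Xi^{-1}(\zeta',\phi(Q))$.

The complement consists of four graphs, each over a wing with a collar removed. The wings $W_1$ and $W_2$ are products of $\R$ with a hemisphere. The wing $W_4$ is obtained by rotating a strip about one of its edges, so it is also the product of $\R$ with a disc. The wing $W_3$ is obtained by rotating a topological half-plane which misses the axis, so it is $\R\times S^1\times[0,\infty)$. In each case the product structure can be chosen to induce the coordinates $(\zeta,\theta)$ on the boundary.

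In these coordinates each wing is attached to $\R\times\Sigma_*$ by $\Xi$. The maps $(\zeta+r\psi,\ \theta+r(\zeta+r\psi))$, $0\le r\le1$, are diffeomorphisms which join the identity to $\Xi$. So $\Xi$ extends over a collar, and we may take the attaching maps to be the identity. Therefore $P_w$ is diffeomorphic to the product of $\R$ with the surface obtained from $\Sigma_*$ by attaching three discs and one half-cylinder. That surface is $\R^2$. \qed

\subsection{Proof of Corollary \ref{c1}}
Take $P=P_\tau\times\R^{m-3}$. Taking a product with a Euclidean space does not change $\Theta$. \qed

\subsection{Proof of Corollary \ref{c2}}
At infinity, $P_\tau$ is asymptotic to the union of $\Pi$ and the two hyperplanes $X_4=\pm h_0$. A similarity which maps $P_\tau$ to $P_{\tau'}$ preserves this union, so it is an isometry. Assertion (3) of Theorem \ref{main} then gives $C^{-2}\le\tau/\tau'\le C^2$. It suffices to take a sequence of values of $\tau$ which decreases fast enough. \qed

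\end{document}
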